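# Weak limits of weakly harmonic maps and applications to compactness in Lorentz spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, in every dimension $n\ge3$, a weak $W^{1,2}$ limit of weakly harmonic maps into a closed manifold need not be weakly harmonic. For a class of targets we find all such limits: they are exactly the maps whose Laplacian is a finite measure. The class contains ellipsoids arbitrarily close to the round sphere $S^m$, $m\ge 3$. With suitable metrics, it also contains $S^2$ and every closed connected manifold of dimension at least three. As an application, we determine for these targets the Lorentz spaces in which convergence of the gradients preserves harmonicity.

## 1 Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded domain and let $N\subset\mathbb R^d$ be a closed manifold with second fundamental form $A$. A map $u\in W^{1,2}(\Omega,N)$ is *weakly harmonic* if
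$$\Delta u=A(u)(\nabla u,\nabla u)\tag{1.1}$$
in the sense of distributions. The energy controls the right-hand side only in $L_1$. It is therefore a long-standing question whether a weak limit of weakly harmonic maps is weakly harmonic (cf., e.g., the introduction of [15], where the question is posed for $p$-harmonic maps and answered for $p=n$).

The answer is positive for round spheres and homogeneous targets, because of conservation laws (cf. [7], [14]). It is positive for all targets if $n=2$ (see [1], [9], [13]) or if the maps are stationary (cf. [10]). To our knowledge, the general case has remained open for every $n\ge3$.

We give a negative answer. For the targets which we call *absorbing*, a map $u\in W^{1,2}(\Omega,N)$ is a weak limit of weakly harmonic maps if and only if $\Delta u$ is a finite measure (see Theorem 5.4). In particular, every map in $C^2(\overline\Omega,N)$ is such a limit. Absorbing targets are exhibited in Theorem 7.1. They include almost every ellipsoid in $\mathbb R^4$.

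The question can be viewed through the criterion of Caetano, Gogatishvili and Opic [6]. It splits compactness in a quasi-Banach function space into compactness in measure and uniform absolute continuity of the quasi-norm. For (1.1) the first property always holds, so the nonlinear term converges in $L_p$ for all $p<1$ (see Corollary 3.3). A counterexample must thus come from perturbations which vanish in measure and whose gradients violate the second property in $L_2$.

Such perturbations are built in Section 4, where they concentrate the error in (1.1) near finitely many points. In Section 6 we show that thin rings of harmonic two-spheres can absorb the concentrated error. The criterion is also used to separate the scales of the perturbations. This gives convergence of the gradients in $L_{2,q}$ for all $q>2$, which is optimal (see Corollary 7.2).

Several ingredients have well-known precedents. The size of the perturbations is the critical one of Cioranescu and Murat [8]. Concentration of two-spheres along curves goes back to [5]. Rivière [12] inserted infinitely many dipoles to obtain everywhere discontinuous weakly harmonic maps into the round $S^2$. The repeated correction of an error is in the spirit of Nash [11].

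## 2 Notation and preliminaries

We write $\mathcal A\lesssim\mathcal B$ if $\mathcal A\le C\mathcal B$ with $C$ independent of the parameters being varied. Throughout, $n\ge3$ and $\Omega\subset\mathbb R^n$ is a bounded domain with smooth boundary.

By $G(x)=c_n|x|^{2-n}$ we denote the solution of $-\Delta G=\delta_0$. If $\chi\in C_c^\infty(\mathbb R^n)$ is radial, then $G*\chi=(\int\chi)\,G$ outside any ball centred at the origin that contains the support of $\chi$.

The Lorentz space $L_{p,q}$ has the quasi-norm $\|f\|_{p,q}=\|t^{1/p-1/q}f^*(t)\|_q$. The space $L_{2,\infty}$ is normable, and
$$\|f\|_{2,\infty}^2=\sup_{s>0}s^2|\{|f|>s\}|,\qquad \|f\|_{2,q}^q\le\|f\|_{2,\infty}^{q-2}\|f\|_2^2\quad(2<q<\infty).\tag{2.1}$$

The target $N$ is a smooth closed connected Riemannian manifold, isometrically embedded in $\mathbb R^d$. Let $\mathcal O$ be a thin tubular neighbourhood of $N$ and let $\Pi:\mathcal O\to N$ be the nearest point projection. For $y\in N$, $P(y)=D\Pi(y)$ is the orthogonal projection onto $T_yN$. The form $A(y)$ is the restriction of $D^2\Pi(y)$ to $T_yN$, and its values are normal to $N$. Put
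$$\mathcal D(\Omega)=\{u\in W^{1,2}(\Omega,N):\Delta u\in L_1(\Omega)\},\qquad T(u)=-P(u)\Delta u .$$
Thus $-T(u)$ is the tension field of $u$.

Mollification shows that the classical chain rule for $\Delta$ holds for bounded $W^{1,2}$ maps with integrable Laplacian. Applying it to $u=\Pi\circ u$, we get
$$\Delta u=A(u)(\nabla u,\nabla u)-T(u),\qquad u\in\mathcal D(\Omega).\tag{2.2}$$
Hence $u$ is weakly harmonic if and only if $u\in\mathcal D(\Omega)$ and $T(u)=0$. For a map $V$ with values in $\mathcal O$ we write
$$T[V]:=T(\Pi\circ V)=-D\Pi(V)\Delta V-P(\Pi V)\,D^2\Pi(V)(\nabla V,\nabla V).\tag{2.3}$$

If $\omega$ is a smooth harmonic map, the linearization of $T[\,\cdot\,]$ at $\omega$ is $\phi\mapsto J_\omega(P(\omega)\phi)$. Here
$$J_\omega\psi=\nabla^*\nabla\psi-\operatorname{tr}R^N(\psi,d\omega)d\omega$$
is the Jacobi operator on sections of $\omega^*TN$. Its zeros are the *Jacobi fields*. In two dimensions, harmonic maps and Jacobi fields depend only on the conformal structure of the domain.

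A finite measure belonging to $W^{-1,2}$ does not charge sets of capacity zero (cf. [2]). The decomposition theorem for such measures proved in [4] therefore gives the following result.

**Proposition 2.1.** *Let $\mu$ be a finite signed measure on $\Omega$ which belongs to $W^{-1,2}(\Omega)$, and let $\eta>0$. Then $\mu=f+\Delta w$, where $\|f\|_1\le|\mu|(\Omega)$, $w\in W_0^{1,2}(\Omega)$ and $\|w\|_\infty+\|\nabla w\|_2\le\eta$.*

## 3 A compactness criterion for gradients

Let $X$ be a quasi-Banach function space over $\Omega$ in the sense of [6]. A set $K\subset X$ has *uniformly absolutely continuous quasi-norm*, written $K\subset\mathrm{UAC}(X)$, if $\sup_{f\in K}\|f\mathbf 1_E\|_X\to0$ as $|E|\to0$. By $X_a$ we denote the set of all $f$ with $\{f\}\subset \mathrm{UAC}(X)$. Vector-valued functions are treated componentwise.

**Theorem 3.1** ([6, Lem. 3.15]; cf. also [6, Thm. 3.17]). *A sequence $\{f_k\}\subset X_a$ converges to $f$ in $X$ if and only if $f_k\to f$ in measure and $\{f_k\}\subset\mathrm{UAC}(X)$.*

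The first assertion of the next theorem is well known (cf., e.g., [3]).

**Theorem 3.2.** *Let $u_k\rightharpoonup u$ in $W^{1,2}(\Omega)$ and $\sup_k\|\Delta u_k\|_1<\infty$. Then $\nabla u_k\to\nabla u$ in measure. If $\{\nabla u_k\}\subset X_a$, then $\nabla u_k\to\nabla u$ in $X$ if and only if $\{\nabla u_k\}\subset\mathrm{UAC}(X)$. In particular, $\nabla u_k\to\nabla u$ in $L_1(\Omega)$.*

*Proof.* Let $\varphi\in C_c^\infty(\Omega)$. Then $\nabla(\varphi u_k)=-\nabla G*\Delta(\varphi u_k)$, the functions $\Delta(\varphi u_k)$ are bounded in $L_1$, and $\nabla G$ is locally integrable. By the Kolmogorov–Riesz theorem, $\{\nabla(\varphi u_k)\}$ is precompact in $L_1(\Omega)$. Its only limit point is $\nabla(\varphi u)$. As $\varphi$ is arbitrary, convergence in measure follows.

The rest is Theorem 3.1, since bounded subsets of $L_2$ are in $\mathrm{UAC}(L_1)$. ∎

**Corollary 3.3.** *Let $u_k$ be weakly harmonic and $u_k\rightharpoonup u$ in $W^{1,2}(\Omega)$. Then $\Delta u$ is a finite measure and*
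$$A(u_k)(\nabla u_k,\nabla u_k)\to A(u)(\nabla u,\nabla u)\quad\text{in }L_p(\Omega),\ 0<p<1.$$
*If $\{\nabla u_k\}\subset\mathrm{UAC}(L_2)$, then $u$ is weakly harmonic.*

*Proof.* Both sides of (1.1) are bounded in $L_1$ along the sequence, so $\Delta u$ is a finite measure. Bounded subsets of $L_1$ are in $\mathrm{UAC}(L_p)$ for $p<1$, and Theorems 3.2 and 3.1 give the stated convergence. In the last case $u_k\to u$ in $W^{1,2}$, and we can pass to the limit in (1.1). ∎

## 4 Concentration of the tension field

**Definition 4.1.** Let $p\in N$ and $a\in T_pN$. A *block of charge $a$* is a map $U=\Pi\circ V$, where $V:\mathbb R^n\to\mathcal O$ is smooth and $V=p+aG$ outside some ball. For $\theta\ge0$ put
$$F_\theta(a)=\inf\int_{\mathbb R^n}\big(|T(U)|+\theta|\nabla U|^2\big),$$
where the infimum is taken over all blocks of charge $a$. We write $F=F_0$.

By (2.3), the integrand is $\lesssim(1+|x|)^{2-2n}$, which is integrable because $n\ge3$.

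A smooth map $U':\mathbb R^n\to N$ which agrees with $U$ outside a compact set is also a block of charge $a$. Indeed, $U'=\Pi(\varphi U'+(1-\varphi)V)$ for a cut-off function $\varphi$ equal to $1$ on that set.

**Lemma 4.2.** *The function $F_\theta$ is upper semicontinuous on $TN$. For $a,b\in T_pN$ and $s\ge0$,*
$$F_\theta(sa)=sF_\theta(a),\qquad F_\theta(a+b)\le F_\theta(a)+|b|,\qquad F_\theta(b)\le|b|.\tag{4.1}$$

*Proof.* Replacing $U$ by $U(\cdot/r)$ multiplies both the charge and the integral by $r^{n-2}$. Also $F_\theta(0)=0$. This gives homogeneity.

Let $\chi$ be a smooth radial probability density supported in $\{1\le|x|\le2\}$, and put $\chi_R=R^{-n}\chi(\cdot/R)$. For $(p',a')\in TN$ near $(p,a)$, the map $V+p'-p+(a'-a)\,G*\chi$ defines a block of charge $a'$. By dominated convergence, its integral is continuous in $(p',a')$. Upper semicontinuity follows.

Now let $V_R=V+b\,G*\chi_R$, which defines a block of charge $a+b$ for large $R$. As $R\to\infty$, we have $V_R\to V$ uniformly and $\nabla V_R\to\nabla V$ in $L_2$. By (2.3),
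$$T[V_R]=\chi_R\,D\Pi(V_R)b+E_R,\qquad E_R\to T[V]\ \text{ in }L_1.\tag{4.2}$$
On the support of $\chi_R$, the map $V_R$ tends uniformly to $p$. This proves the second relation in (4.1). The third is its case $a=0$. ∎

To insert a block into a discontinuous map, we embed it in a family indexed by $N$.

**Lemma 4.3.** *Let $a\in T_pN$, $\theta\ge0$ and $\eta>0$. There are $R>0$ and smooth maps $W:N\times\mathbb R^n\to\mathbb R^d$ and $Y:N\to\mathbb R^d$ such that:*

(i) *all points $y+W(y,x)$ lie in a compact subset of $\mathcal O$;*

(ii) *$W(y,x)=Y(y)G(x)$ for $|x|\ge R$, and $Y(p)=a$;*

(iii) *the block $U=\Pi(p+W(p,\cdot))$ satisfies $\int(|T(U)|+\theta|\nabla U|^2)<F_\theta(a)+\eta$.*

*Proof.* Take a block $\Pi\circ V$ satisfying the inequality in (iii). The map $V$ extends continuously to $S^n=\mathbb R^n\cup\{\infty\}$, and we may assume that it is null-homotopic in $\mathcal O$. Indeed, modify $V$ in $B(0,2\rho)$ so that it equals $V(0)$ in $B(0,\rho)$. Then insert there a rescaled copy of a fixed smooth representative of $-[V]\in\pi_n(\mathcal O,V(0))$. In $B(0,2\rho)$ the first and second derivatives of the new map are $O(\rho^{-1})$ and $O(\rho^{-2})$. Hence the integral changes by $O(\rho^{n-2})$.

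First cutting off the tail $aG$ and then contracting, we obtain a smooth homotopy $V_s:\mathbb R^n\to\mathcal O$, $0\le s\le1$, with $V_1=V$ and $V_0\equiv p$. For a large fixed $R$ and a smooth function $c$, it satisfies $V_s=p+c(s)aG$ on $\{|x|\ge R\}$.

Take a smooth function $s:N\to[0,1]$ with $s(p)=1$, and put $W(y,x)=V_{s(y)}(x)-p$. Then (ii) and (iii) hold. So does (i), provided that the support of $s$ is sufficiently close to $p$. ∎

**Proposition 4.4.** *Let $u\in\mathcal D(\Omega)$, let $D\subset\Omega$ be open, $\theta\ge0$ and $\eta>0$. There is $v\in\mathcal D(\Omega)$, equal to $u$ outside a compact subset of $D$, such that $\|v-u\|_1\le\eta$ and*
$$\int_D\big(|T(v)|+\theta|\nabla(v-u)|^2\big)\le\int_DF_\theta(T(u))+\eta.$$
*If $u$ is smooth, then so is $v$.*

*Proof.* Almost every $x_0\in D$ is a Lebesgue point of $u$, $\Delta u$, $F_\theta(T(u))$ and, in the $L_2$ sense, of $\nabla u$. At almost every such point, moreover, $p:=u(x_0)\in N$ and $\partial_iu(x_0)\in T_pN$. Fix one of these points, say $x_0=0$, and put $a=-P(p)\Delta u(0)$.

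Take $W,Y,U$ from Lemma 4.3. Let $B=B(0,1)$. Choose a radial $\chi\in C_c^\infty(B)$ such that $0\le\chi\le1$, $c:=\int\chi>0$ and $|a|(|B|-c)\le\eta|B|$. For small $h>0$ define $r$ by
$$r^{n-2}=c\,h^n,$$
so that $r/h\to0$ as $h\to0$. Put
$$Z(y,x)=W(y,x/r)-h^2\,Y(y)\,(G*\chi)(x/h),$$
$$\Psi(y,x)=\Pi(y+Z(y,x)),\qquad v(x)=\Psi(u(x),x).$$
We extend $\Psi$ to $y\in\mathcal O$ by composing it with $\Pi$. Near $\partial B(0,h)$ and outside this ball, the two terms of $Z$ cancel, so $v=u$ there.

Let $\Pi'$ and $\Pi''$ denote the derivatives of $\Pi$ at $u+Z(u,x)$. By the chain rule, $\Delta v=I_1+I_2+I_3$ in $B(0,h)$, where
$$I_1=\partial_y\Psi\,\Delta u+\partial_y^2\Psi(\nabla u,\nabla u)+\chi(x/h)\,\Pi'Y(u),$$
$$I_2=r^{-2}\big(\Pi'\Delta W+\Pi''(\nabla W,\nabla W)\big),$$
$$|I_3|\lesssim r^{n-2}|x|^{1-n}(1+|\nabla u|).$$
The derivatives of $W$ are taken in the second variable and evaluated at $(u(x),x/r)$. The term $I_3$ collects the mixed derivatives of $\Psi$ and all terms containing $\nabla (G*\chi)$. We examine the three terms as $h\to0$.

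*The term $I_1$.* Substitute $x=h\xi$. The maps $\Psi(\cdot,h\xi)$ are uniformly bounded in $C^2$ and, for $\xi\ne0$, they tend to $\Pi$ in $C^2$. Since $0$ is a Lebesgue point and $A(p)$ takes normal values, $-P(v)I_1$ tends in $L_1(B,d\xi)$ to $a(1-\chi(\xi))$. Thus
$$h^{-n}\int_{B(0,h)}|P(v)I_1|\to|a|(|B|-c).$$

*The term $I_2$.* Substitute $x=r\xi$. Then $u(r\xi)\to p$ locally in measure. Hence $-r^2P(v)I_2\to T(U)(\xi)$ locally in measure, with the majorant $C(1+|\xi|)^{2-2n}$. Thus
$$h^{-n}\int_{B(0,h)}|P(v)I_2|\to c\int_{\mathbb R^n}|T(U)|.$$

*The term $I_3$.* The averages of $|\nabla u|$ over small balls centred at $0$ are bounded. Summation over dyadic annuli gives $\int_{B(0,h)}|I_3|\lesssim r^{n-2}h=o(h^n)$.

Further,
$$\nabla(v-u)=(\partial_y\Psi-P(u))\nabla u+O(h)+r^{-1}\Pi'\nabla W.$$
We use the first substitution for the first two terms and the second substitution for the last term. This yields
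$$h^{-n}\int_{B(0,h)}|\nabla(v-u)|^2\to c\int_{\mathbb R^n}|\nabla U|^2.$$
The first substitution also gives $\int_{B(0,h)}|v-u|=o(h^n)$. Consequently, for all small $h$,
$$\int_{B(0,h)}\big(|T(v)|+\theta|\nabla(v-u)|^2\big)\le\int_{B(0,h)}\big(F_\theta(T(u))+3\eta\big),\qquad\int_{B(0,h)}|v-u|\le\eta|B(0,h)|.$$

By the Vitali covering theorem, we can select finitely many disjoint closed balls of this kind in $D$ such that the integral of $|T(u)|$ over the rest of $D$ is at most $\eta$. We modify $u$ in each of them. Since $\eta$ is arbitrary, the result follows. ∎

**Corollary 4.5.** (i) *If $U$ is a block of charge $a$, then $F(a)\le\int F(T(U))$.*

(ii) *$F(a+b)\le F(a)+F(b)$ for $a,b\in T_pN$.*

(iii) *For every geodesic $\gamma$, the function $t\mapsto F(\gamma'(t))$ is non-decreasing.*

(iv) *Either $F\equiv0$, or there is a unit speed geodesic $\gamma$ with $F(\gamma'(t))=1$ for all $t\ge0$.*

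*Proof.* (i) Apply Proposition 4.4 to $U$ in a large ball. The resulting map is a block of charge $a$, and the integral of $|T(U)|$ outside the ball is small.

(ii) Both terms in (4.2) are tangent to $N$ at $\Pi V_R$. By (i) and (4.1),
$$F(a+b)\le\int\chi_R\,F(D\Pi(V_R)b)+\|E_R\|_1.$$
Let $R\to\infty$, use upper semicontinuity, and take the infimum over $V$.

(iii) Let $p=\gamma(0)$, $a=\gamma'(0)$ and $0<\eta<t$. Take a smooth concave function $\beta$ with $\beta(s)=s$ for $s\le t-\eta$ and $\beta(s)=t$ for large $s$. Put $f=\beta(G)$. Then $-\Delta f$ is a probability density supported in $\{t-\eta\le f\le t\}$, and
$$T(\gamma\circ f)=(-\Delta f)\,\gamma'(f).$$
Using a cut-off function on $\{R\le|x|\le2R\}$, replace the tail $\gamma(G)=p+aG+O(G^2)$ by $p+aG$. We obtain a block of charge $a$, and $T$ changes by $O(R^{2-n})$ in $L_1$. By (i), $F(a)\le\sup_{t-\eta\le s\le t}F(\gamma'(s))$. Let $\eta\to0$ and use upper semicontinuity.

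(iv) The maximum $M$ of $F$ over unit vectors is attained, and $M\le1$. By (i), $F(a)\le M\int|T(U)|$ for every block of charge $a$. Hence $F(a)\le MF(a)$, so $M=0$ or $M=1$. In the latter case apply (iii). ∎

## 5 Absorbing targets and weak limits of weakly harmonic maps

**Definition 5.1.** The manifold $N$ is called *absorbing* (in dimension $n$) if $F\equiv0$.

In this section $N$ is absorbing. The upper semicontinuous functions $F_\theta$ decrease to $0$ as $\theta\downarrow0$. By Dini's theorem on the unit tangent bundle, we can fix $\theta>0$ such that
$$F_\theta(a)\le|a|/4\quad\text{for all }a\in TN.\tag{5.1}$$

**Lemma 5.2.** *Let $u\in\mathcal D(\Omega)$, let $T(u)=0$ a.e. outside an open set $D\subset\Omega$, and let $\eta>0$. There is $v\in\mathcal D(\Omega)$, equal to $u$ outside a compact subset of $D$, such that*
$$\|T(v)\|_1+\theta\|\nabla(v-u)\|_2^2\le\tfrac12\|T(u)\|_1,\qquad\|\nabla(v-u)\|_{2,\infty}\le2\eta.$$

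*Proof.* We may assume that $T(u)\ne0$. Using a fine grid, split $D$, up to a null set, into disjoint open sets $D_1,\dots,D_J$ with $\int_{D_j}|T(u)|\le\theta\eta^2$.

Apply Proposition 4.4 in $D_j$ with a parameter $\eta_j\le\min\{\theta\eta^2/2,\ \|T(u)\|_1/(4J)\}$. Denote the result by $v_j$, and put
$$g_j=|\nabla(v_j-u)|,\qquad v=u+\sum_j(v_j-u).$$
By (5.1), the first required inequality holds, and $\|g_j\|_2\le\eta$.

As $\eta_j\to0$, we have $v_j\rightharpoonup u$ in $W^{1,2}$, and $\|\Delta v_j\|_1$ stays bounded by (2.2). Theorem 3.2 shows that $\|g_j\|_1\to0$. The function $m_j(s)=s^2|\{g_j>s\}|$ satisfies
$$m_j(s)\le\min\{\eta^2,\ s\|g_j\|_1\},\qquad\lim_{s\to\infty}m_j(s)=0.$$
We can therefore choose $\eta_1,\dots,\eta_J$ successively so that the sets $\{s:m_j(s)>\eta^2/J\}$ are pairwise disjoint. Then $\sum_jm_j\le2\eta^2$. The $g_j$ have disjoint supports, so (2.1) gives the second inequality. ∎

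**Theorem 5.3.** *Let $u$, $D$ and $\eta$ be as in Lemma 5.2. There is a weakly harmonic map $v$ such that $v-u\in W_0^{1,2}(\Omega)$, $v=u$ a.e. outside $D$, and*
$$\|\nabla(v-u)\|_2^2\le C\|T(u)\|_1,\qquad\|\nabla(v-u)\|_{2,\infty}\le\eta,$$
*where $C$ depends only on $N$ and $n$.*

*Proof.* Starting from $u_0=u$, apply Lemma 5.2 repeatedly with the parameters $2^{-k}\eta'$, $k\ge0$. We obtain maps $u_k$ with
$$\|T(u_k)\|_1\le2^{-k}\|T(u)\|_1,\qquad\|\nabla(u_{k+1}-u_k)\|_2^2\le\theta^{-1}2^{-k}\|T(u)\|_1.$$
Thus $u_k$ converges in $W^{1,2}$ to a map $v\in W^{1,2}(\Omega,N)$ which satisfies the first estimate. Passing to the limit in (2.2), we see that $v$ is weakly harmonic.

Since $L_{2,\infty}$ is normable, $\|\nabla(v-u)\|_{2,\infty}\lesssim\eta'$. It remains to take $\eta'$ small. ∎

**Theorem 5.4.** *Let $N$ be absorbing and $u\in W^{1,2}(\Omega,N)$. The following conditions are equivalent:*

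(i) *$u$ is the weak $W^{1,2}$ limit of a sequence of weakly harmonic maps;*

(ii) *$\Delta u$ is a finite measure on $\Omega$;*

(iii) *there are weakly harmonic maps $u_k$ with the same trace as $u$ such that $u_k\rightharpoonup u$ in $W^{1,2}$ and $\nabla u_k\to\nabla u$ in $L_{2,q}(\Omega)$ for all $q\in(2,\infty]$.*

*Proof.* Clearly (iii) implies (i), and (i) implies (ii) by Corollary 3.3.

Assume (ii). Applying Proposition 2.1 to the components of $\Delta u$, we find $w_k\in W_0^{1,2}$ such that $w_k\to0$ in $W^{1,2}\cap L_\infty$ and $\Delta(u-w_k)$ is bounded in $L_1$. For large $k$ put $\tilde u_k=\Pi(u-w_k)$. These maps belong to $\mathcal D(\Omega)$, have the trace of $u$, and converge to $u$ in $W^{1,2}$. By (2.3), $\|T(\tilde u_k)\|_1$ is bounded.

Apply Theorem 5.3 to $\tilde u_k$ with $D=\Omega$ and $\eta=1/k$. The resulting weakly harmonic maps $u_k$ are bounded in $W^{1,2}$, and $\nabla u_k\to\nabla u$ in $L_{2,\infty}$. Together with the Poincaré inequality and (2.1), this gives (iii). ∎

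## 6 A criterion for a target to be absorbing

We identify $S^2$ with $\mathbb R^2\cup\{\infty\}$. Let $\omega:S^2\to N$ be a smooth harmonic map, let $q=\omega(\infty)$, and let $a\in T_qN$ be a unit vector. Put
$$\kappa=\max\{\langle a,\psi(\infty)\rangle:\ \psi\text{ is a Jacobi field along }\omega,\ \|\psi\|_\infty\le1\}.$$
The maximum exists because the Jacobi fields form a finite-dimensional space.

Fix a smooth function $\Gamma$ on $\mathbb R^2$ with $\Gamma(z)=-\frac1{2\pi}\log|z|$ for $|z|\ge1$. Write $\mathcal L\phi=J_\omega(P(\omega)\phi)$, computed in the Euclidean metric of $\mathbb R^2$. Note that
$$|\nabla^j(\omega-q)(z)|\lesssim(1+|z|)^{-1-j}\quad(j=0,1,2),\qquad|\Delta\omega|\lesssim|\nabla\omega|^2.\tag{6.1}$$
By (2.3),
$$|\mathcal L\phi|\lesssim|\Delta\phi|+|\nabla\omega||\nabla\phi|+|\nabla\omega|^2|\phi|.\tag{6.2}$$

**Lemma 6.1.** *For every $\eta>0$ there is $\zeta\in C_c^\infty(\mathbb R^2,\mathbb R^d)$ such that $\|\mathcal L(a\Gamma+\zeta)\|_{L_1(\mathbb R^2)}\le\kappa+\eta$.*

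*Proof.* By (6.1) and (6.2), $\mathcal L(a\Gamma)$ is an integrable section of $\omega^*TN$. The Hahn–Banach theorem gives
$$\inf_\zeta\|\mathcal L(a\Gamma+\zeta)\|_1=\sup_\psi\int\langle\mathcal L(a\Gamma),\psi\rangle.$$
Here $\psi$ runs over the sections with $\|\psi\|_\infty\le1$ which solve $J_\omega\psi=0$ weakly in $\mathbb R^2$.

Such a section is smooth in $\mathbb R^2$. A point has capacity zero in two dimensions, so its bounded singularity at $\infty$ is removable. Thus $\psi$ is a Jacobi field on $S^2$, and $|\nabla\psi|\lesssim|z|^{-2}$. By Green's formula and (6.1),
$$\int_{|z|<R}\langle\mathcal L(a\Gamma),\psi\rangle=\frac1{2\pi R}\int_{|z|=R}\langle a,\psi\rangle+O(R^{-1}\log R)\to\langle a,\psi(\infty)\rangle\le\kappa.\qquad∎$$

**Proposition 6.2.** *Let $\gamma$ be the geodesic with $\gamma(0)=q$ and $\gamma'(0)=a$. Then $F(\gamma'(t))\le\kappa$ for all $t<0$.*

*Proof.* We place a concentrated copy of $\omega$ in each normal plane of a sphere of codimension two. For $x=(x',x_n)\in\mathbb R^{n-1}\times\mathbb R$ put $z=(|x'|-1,x_n)$. Let $S=\{z=0\}$ and $\sigma=\mathcal H^{n-2}(S)$. For functions of $z$,
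$$\Delta=\Delta_z+\frac{n-2}{1+z_1}\,\partial_{z_1},\qquad dx=\sigma(1+z_1)^{n-2}\,dz.\tag{6.3}$$

*Step 1. An almost harmonic potential.* Fix $\eta>0$ and $\vartheta\in C_c^\infty(\{|z|<1/2\})$ with $\vartheta=1$ near $0$. Put $H_0=-\frac1{2\pi}\vartheta(z)\log|z|$. By (6.3) and the divergence theorem, $\Delta H_0$ is integrable on $\mathbb R^n\setminus S$ and has integral $\sigma$.

By the Hahn–Banach and Liouville theorems, $\Delta C_c^\infty(\mathbb R^n)$ is dense in the space of integrable functions with integral zero. Hence there is a smooth function $\Theta$, equal to $\sigma G$ outside a ball, such that $H=H_0+\Theta$ satisfies
$$\int_{\mathbb R^n\setminus S}|\Delta H|\le\eta.\tag{6.4}$$
Averaging over rotations of $x'$, we may assume that $\Theta$ depends only on $z$. Let $c_0$ be its value on $S$.

*Step 2. The block.* Take $\zeta$ from Lemma 6.1 and put $\phi=a\Gamma+\zeta$. For small $\lambda>0$ set
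$$\delta=\lambda^3,\qquad\ell=\lambda\Big(c_0+\frac1{2\pi}\log\frac1\delta\Big),\qquad p=\gamma(-\ell),\qquad b=\gamma'(-\ell).$$
Then $\ell$ is comparable to $\lambda\log(1/\lambda)$, so $\ell^2=o(\lambda)$. Writing $f_\delta(z)=f(z/\delta)$, define
$$V=p+\lambda b\Big[\vartheta\Big(\Gamma_\delta+\frac1{2\pi}\log\frac1\delta\Big)+\Theta\Big]+\vartheta(\omega_\delta-q)+\lambda\zeta_\delta.$$
This map is smooth and equals $p+\lambda\sigma bG$ outside a ball. The formulas in Steps 3 and 4 show that $\operatorname{dist}(V,N)\lesssim\ell$. Thus $\Pi\circ V$ is a block of charge $\lambda\sigma b$.

*Step 3. The region $|z|\ge\lambda$.* Here $V=p+\lambda bH+\vartheta(\omega_\delta-q)$. By (6.1), the integrals over this region satisfy
$$\int|\Delta(\vartheta(\omega_\delta-q))|\lesssim\frac\delta\lambda,\qquad\int|\nabla V|^2\lesssim\lambda^2\log\frac1\lambda+\frac{\delta^2}{\lambda^2}.$$
Together with (2.3) and (6.4), this yields
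$$\int_{|z|\ge\lambda}|T[V]|\le C_N\eta\lambda+o(\lambda),\tag{6.5}$$
where $C_N=\sup|D\Pi|$.

*Step 4. The region $|z|<\lambda$.* Here $V=\omega_\delta+w$, where $w=\lambda\phi_\delta+e$ and
$$e=(p+\ell b-q)+\lambda(b-a)\Gamma_\delta+\lambda b(\Theta-c_0).$$
Put $\rho=\delta+|z|$. Since $|p+\ell b-q|\lesssim\ell^2$ and $|b-a|\lesssim\ell$, on the disc $|z|<\lambda$ we have
$$|e|\lesssim\ell^2,\qquad|\nabla e|\lesssim\lambda\ell/\rho,\qquad\int|\Delta_ze|\,dz\lesssim\lambda\ell,$$
$$|w|\lesssim\ell,\qquad|\nabla w|\lesssim\lambda/\rho,\qquad\int|\Delta_zw|\,dz\lesssim\lambda.$$
Also $|\nabla\omega_\delta|\lesssim\delta/\rho^2$.

Let $T_2$ be the operator (2.3) in the variable $z$, and let $\mathcal L_\delta$ be its linearization at $\omega_\delta$. By (6.3), $|T[V]-T_2[V]|\lesssim|\nabla V|$, and
$$\int|\nabla V|\,dz\lesssim\delta\log(1/\delta)+\lambda^2.$$
Since $T_2[\omega_\delta]=0$, Taylor's formula and (6.1) give
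$$|T_2[V]-\mathcal L_\delta w|\lesssim|w|^2|\nabla\omega_\delta|^2+|w||\Delta_zw|+|\nabla w|^2.$$
The integral of the right-hand side is $O(\ell^2)$. By (6.2), so is the integral of $|\mathcal L_\delta e|$. Finally, $\|\mathcal L_\delta\phi_\delta\|_1=\|\mathcal L\phi\|_1\le\kappa+\eta$. Therefore
$$\int_{|z|<\lambda}|T[V]|\,dx\le\lambda\sigma(\kappa+\eta)+o(\lambda).\tag{6.6}$$

*Step 5. Conclusion.* Let $t<0$. For small $\lambda$ we have $t<-\ell$. By Corollary 4.5(iii), (6.5) and (6.6),
$$F(\gamma'(t))\le F(b)\le\kappa+\eta+C_N\eta/\sigma+o(1).$$
Let $\lambda\to0$ and then $\eta\to0$. ∎

After a rotation of $S^2$, Proposition 6.2 applies at any point of $\omega(S^2)$.

**Definition 6.3.** A *rigid sphere* is the image $\Sigma$ of a harmonic embedding $S^2\to N$ all of whose Jacobi fields are tangent to $\Sigma$.

A non-empty compact set $\Sigma\subset N$ is a *sink* if $F(b)=0$ whenever $b$ is the initial velocity of a shortest geodesic from a point of $N\setminus\Sigma$ to $\Sigma$.

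**Theorem 6.4.** (i) *Every rigid sphere is a sink.*

(ii) *If $N$ is not absorbing, there is a unit speed geodesic $\mathbb R\to N$ whose distance from each sink is constant.*

(iii) *If $F=0$ on $T_qN$ for all $q$ in a non-empty open set $Q\subset N$, then $N$ is absorbing.*

*Proof.* (i) A shortest geodesic meets the sphere orthogonally. Thus Proposition 6.2 applies with $\kappa=0$.

(ii) Take $\gamma$ from Corollary 4.5(iv). Let $\Sigma$ be a sink and put $f(t)=\operatorname{dist}(\gamma(t),\Sigma)$. Suppose that $t>0$, $f(t)>0$ and $f'(t)$ exists. Let $b$ be the unit initial velocity of a shortest geodesic from $\gamma(t)$ to $\Sigma$. By (4.1),
$$1=F(\gamma'(t))\le F(sb)+|\gamma'(t)-sb|=|\gamma'(t)-sb|\quad\text{for all }s>0.$$
Hence $\langle\gamma'(t),b\rangle\le0$. The first variation formula gives $f'(t)=-\langle\gamma'(t),b\rangle\ge0$.

The function $f$ is Lipschitz, and $f'=0$ a.e. on $\{f=0\}$. So $f$ is non-decreasing on $[0,\infty)$ and, being bounded, has a limit. Choose $t_k\to\infty$ such that $\gamma'(t_k)$ converges in $TN$. The limit of the geodesics $\gamma(t_k+\cdot)$ has the required property.

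(iii) By Corollary 4.5(iii), every point of $Q$ is a sink. Suppose that there is a geodesic $\gamma$ as in (ii). By the first variation formula, all shortest geodesics from $\gamma(0)$ to points of $Q$ are orthogonal to $\gamma'(0)$. Thus $Q\subset\exp_{\gamma(0)}(\gamma'(0)^\perp)$. This set has measure zero, a contradiction. ∎

## 7 Applications

For $\alpha\in(0,\infty)^{m+1}$ consider the ellipsoid $\mathcal E_\alpha=\{y\in\mathbb R^{m+1}:\sum_i\alpha_iy_i^2=1\}$.

**Theorem 7.1.** *The following manifolds are absorbing in every dimension $n\ge3$, so that Theorem 5.4 applies to them:*

(i) *$\mathcal E_\alpha$ for almost every $\alpha$, if $m=3$;*

(ii) *$\mathcal E_\alpha$ for any $m\ge3$, if the $\alpha_i$ are pairwise distinct and sufficiently close to $1$;*

(iii) *every closed connected manifold of dimension $m\ge3$, with a suitable metric;*

(iv) *$S^2$ with any metric for which every geodesic ray meets the set where the Gauss curvature $K$ is negative. Such metrics exist arbitrarily $C^1$-close to the round one.*

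*Proof.* (i) and (ii). Harmonic maps into $\mathcal E_\alpha$ satisfy
$$\Delta u_j+\alpha_j\Lambda(u)u_j=0,\qquad\Lambda(u)=\frac{\sum_i\alpha_i|\nabla u_i|^2}{\sum_i\alpha_i^2u_i^2}.\tag{7.1}$$
For a set $I$ of three indices, let $\Sigma_I=\{y\in\mathcal E_\alpha:y_j=0\text{ for }j\notin I\}$. This two-sphere is totally geodesic, so its conformal parametrization $\omega$ is harmonic.

Let $\mu_0\le\mu_1\le\dots$ be the eigenvalues of $-\Delta f=\mu\Lambda(\omega)f$ on $S^2$. By conformal invariance, they can be computed in the induced metric of $\Sigma_I$. They depend only on $(\alpha_i)_{i\in I}$, and the min-max principle shows that the dependence is continuous.

Let $\psi$ be a Jacobi field along $\omega$ and $j\notin I$. Since $\omega_j=0$, linearizing (7.1) gives $-\Delta\psi_j=\alpha_j\Lambda(\omega)\psi_j$. Thus $\Sigma_I$ is rigid if no $\alpha_j$ with $j\notin I$ is an eigenvalue. By Fubini's theorem, all the spheres $\Sigma_I$ are rigid for almost every $\alpha$.

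Let $m=3$. Along a unit speed geodesic, (7.1) becomes $y_j''+\alpha_j\Lambda y_j=0$ with $\inf\Lambda>0$. So each coordinate has a zero, and the geodesic meets each of the four spheres $\Sigma_I$. If its distances from them were constant, it would lie in their empty intersection. Theorem 6.4 gives (i).

For $\alpha=(1,\dots,1)$ the eigenvalues are $0,1,1,1,3,\dots$. Hence, for nearby $\alpha$, exactly three eigenvalues lie in $(1/2,2)$. By (7.1) they are the numbers $\alpha_i$, $i\in I$, with eigenfunctions $\omega_i$. Thus all the spheres $\Sigma_I$ are rigid in case (ii).

Suppose that (ii) fails along a sequence $\alpha\to(1,\dots,1)$. A subsequence of the geodesics given by Theorem 6.4(ii) converges to a great circle on which $\sum_{i\in I}y_i^2$ is constant for every $I$. Since $m+1\ge4$, each $y_i^2$ is then constant, which is impossible.

(iii) Take a chart containing $\overline B(0,3)\subset\mathbb R^m$ and a small $\eta>0$. Let $B_1,\dots,B_{2m}$ be the closed balls of radius $\eta$ centred at the points $\pm e_i$. Choose a metric which is Euclidean on $B(0,3)\setminus\bigcup_jB_j$, and for which each $B_j$ contains an open set isometric to $S^2\times B^{m-2}$ with the metric
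$$(1+|y|^2)\,g_{S^2}+|dy|^2.$$
The inclusion of $\Sigma_j=S^2\times\{0\}$ is harmonic. The $y$-component of a Jacobi field satisfies $\Delta\psi=2\psi$ and hence vanishes. So $\Sigma_j$ is rigid.

Let $|q|<\eta$ and consider a shortest geodesic from $q$ to $\Sigma_j$. Its part before the first contact with $B_j$ has length at most $1+O(\eta)$. This part therefore stays in $B(0,3)$ and avoids the other balls, so it is a straight segment.

By Theorem 6.4(i), $F$ thus vanishes on $2m$ vectors of $T_qN$ lying within $O(\eta)$ of the vectors $\pm e_i$. For small $\eta$ their non-negative combinations fill $T_qN$. Corollary 4.5(ii) and Theorem 6.4(iii) give the result.

(iv) A conformal diffeomorphism $S^2\to N$ is harmonic. Its Jacobi fields correspond to the vector fields on $N$ with $\nabla^*\nabla\psi=K\psi$. They satisfy
$$\tfrac12\Delta|\psi|^2=|\nabla\psi|^2-K|\psi|^2.$$
If $K(q)<0$, the length of a non-zero Jacobi field cannot attain its maximum at $q$. Hence $\kappa<1$ for all unit vectors at $q$. By Proposition 6.2, a geodesic as in Corollary 4.5(iv) avoids $\{K<0\}$ for $t>0$. By hypothesis there is no such geodesic, and so $F\equiv0$.

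To obtain examples, take a maximal $\eta$-separated set $\{x_j\}$ in the round sphere $(S^2,g_0)$. Choose smooth functions $s_\eta$, bounded uniformly in $\eta$, which equal $2$ outside the discs $B(x_j,\eta/3)$ and have integral zero on each Voronoi cell. Then $s_\eta\to0$ weakly-$*$ in $L_\infty$. By elliptic estimates, the solutions of $\Delta f_\eta=s_\eta$ with mean zero tend to $0$ in $C^1$.

The metric $e^{2f_\eta}g_0$ has curvature $e^{-2f_\eta}(1-s_\eta)$, which is negative outside the discs. For small $\eta$, its geodesics have $g_0$-curvature at most $\|\nabla f_\eta\|_\infty\le1$. Hence no geodesic ray stays in one of the discs. ∎

**Corollary 7.2.** *Let $N$ be as in Theorem 7.1, $0<p<\infty$ and $0<q\le\infty$. The following conditions are equivalent:*

(i) *whenever $u_k$ are weakly harmonic, $u_k\rightharpoonup u$ in $W^{1,2}(\Omega)$ and $\nabla u_k\to\nabla u$ in $L_{p,q}(\Omega)$, the map $u$ is weakly harmonic;*

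(ii) *either $p>2$, or $p=2$ and $q\le2$.*

*Proof.* If (ii) holds, then $L_{p,q}(\Omega)\hookrightarrow L_2(\Omega)$, and (i) follows from Theorem 3.1 and Corollary 3.3. Otherwise $L_{2,r}(\Omega)\hookrightarrow L_{p,q}(\Omega)$ for some $r\in(2,\infty]$. Then we apply Theorem 5.4 to a map $u\in C^\infty(\overline\Omega,N)$ which is not harmonic. ∎

**Corollary 7.3.** *If $N$ is as in Theorem 7.1, there is a non-constant weakly harmonic map $\mathbb R^n\to N$ which is constant outside the unit ball.*

*Proof.* Take a smooth non-constant map $u$ which is constant outside $D=B(0,1)$. Apply Theorem 5.3 with $\Omega=B(0,2)$ and $\eta<\|\nabla u\|_{2,\infty}$, and extend the result by that constant. ∎

**Remark 7.4.** By [14] and Theorem 5.4, homogeneous targets of positive dimension are not absorbing. Theorem 7.1(ii) shows that the weak closedness known for the round $S^m$, $m\ge3$, is lost under arbitrarily small real-analytic perturbations of the metric. We do not characterize all absorbing manifolds. In particular, we leave open the case of ellipsoids in $\mathbb R^3$.
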